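\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sh}{\mathsf h}
\newcommand{\sx}{\mathsf x}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

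\title{Gaussian Critical Window of the Binary Perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the width and shape of the critical window of the binary (Ising) perceptron. Let $M_N$ be the number of independent Gaussian half-spaces through the origin that can be imposed on $\{\pm1\}^N$ before the last vertex is lost. Work of Ding and Sun, Huang, and Shmalo gives the Krauth--M\'ezard law $M_N/N\to\alpha_\star\approx0.833$. The fluctuations of $M_N$ were conjectured to have order $\sqrt N$, but were only known to be $o(N)$.

We prove that $(M_N-\E M_N)/\sqrt N$ converges, with all moments, to a Gaussian with an explicit variance, approximately $0.345$. We also show that near capacity any two distant solutions have the replica symmetric overlap, and that $M_N-\E M_N$ can be estimated in polynomial time. The proof uses the two computer-verified inequalities behind the first-order law and needs no new numerics.
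\end{abstract}

\maketitle

\section{Introduction}

A neuron with weights $\sigma\in\{\pm1\}^N$ stores a pattern $g\in\RR^N$ if $\ip g\sigma\ge0$. Storing $t$ patterns at once is the constraint satisfaction problem (CSP)
\begin{equation}\label{eq:csp}
\{\ip{g_1}\sigma\ge0\}\wedge\dots\wedge\{\ip{g_t}\sigma\ge0\}.
\end{equation}
As random patterns arrive, solutions are lost, and at some moment the last one disappears. What is the distribution of that moment?

\begin{definition}[Binary perceptron]
Let $g_1,g_2,\dots$ be independent with law $\mathcal N(0,N^{-1}I_N)$. Let $S_t\subset\{\pm1\}^N$ be the set of solutions of \eqref{eq:csp}, and let $Z_t=|S_t|$. The \textbf{capacity} is $M_N=\max\{t:S_t\ne\emptyset\}$.
\end{definition}

Let $\varphi$ and $\Psi$ be the standard Gaussian density and upper tail. Given $q\in(0,1)$ and $\psi>0$, put
\[
b=1-q,\quad \ell(x)=\log\Psi(-x/\sqrt b),\quad F=\ell',\quad \sH\sim\mathcal N(0,\psi),\quad \sh\sim\mathcal N(0,q).
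\]
Krauth and M\'ezard \cite{KM} predicted the capacity from the equations
\begin{equation}\label{eq:KM}
q=\E\tanh^2\sH,\quad \psi=\alpha_\star\E F(\sh)^2,\quad \E\log(2\cosh\sH)-\frac{\psi b}2+\alpha_\star\E\ell(\sh)=0.
\end{equation}
We fix the solution of \cite[Proposition 1.3]{DS}, for which $\alpha_\star\approx0.8331$, $q\approx0.5639$ and $\psi\approx2.5764$. The prediction has been confirmed to first order.

\begin{proposition}[Sharp threshold \cite{DS,NS,Huang,Shm}]\label{prop:state}
$M_N/N\to\alpha_\star$ in probability.
\end{proposition}

The next question concerns the \emph{critical window}: the range of $t$ over which the probability that \eqref{eq:csp} is satisfiable falls from nearly one to nearly zero. For the symmetric perceptron, whose constraints are $|\ip{g_i}\sigma|\le K$, Altschuler \cite{Alt} bounded the width by $O(\log N)$, and Sah and Sawhney \cite{SS} found the limit law. That model is a tractable stand-in for \eqref{eq:csp}. For \eqref{eq:csp} itself, \cite[Section 2]{Alt} records a conjecture of Ding and Sun that the width is $\Theta(\sqrt N)$, because the barycenter of the solution set fluctuates. We know of no earlier upper bound that improves on $N$ by a power.

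We prove this conjecture and identify the limit law. Define
\begin{equation}\label{eq:tau}
c_\star=-\E\ell(\sh),\qquad \tau^2=\Var(\log\cosh\sH)+\alpha_\star\Var(\ell(\sh))-q\psi .
\end{equation}

\begin{theorem}[\textbf{Main result:} Gaussian critical window]\label{thm:main}
We have $\tau^2>0$, and
\[
\frac{M_N-\E M_N}{\sqrt N}\longrightarrow\mathcal N\Big(0,\frac{\tau^2}{c_\star^2}\Big)
\]
in distribution and with all moments. In particular, for every $x\in\RR$, the probability that \eqref{eq:csp} is satisfiable at $t=\lfloor\E M_N+x\sqrt N\rfloor$ tends to $\Psi(c_\star x/\tau)$.
\end{theorem}

The capacity inherits its fluctuations from the number of solutions shortly before the window.

\begin{theorem}[\textbf{Fluctuations}: entropy]\label{thm:entropy}
If $M/N\to\alpha_\star$ and $(\E M_N-M)/\sqrt N\to\infty$, then in distribution
\[
\frac{\log(1+Z_M)-\E\log(1+Z_M)}{\sqrt N}\longrightarrow\mathcal N(0,\tau^2).
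\]
\end{theorem}

No efficient algorithm is known that finds a solution near capacity. The proof nevertheless shows that one can efficiently tell where a given instance sits in the window.

\begin{corollary}[Prediction]\label{cor:alg}
For every $\eps>0$ there is a randomized polynomial-time algorithm, in the real-number model, that reads $g_1,\dots,g_{\lfloor\alpha_\star N\rfloor}$ and outputs a number $\widehat M$ with
\[
\limsup_{N\to\infty}\PP\big(|M_N-\E M_N-\widehat M|>\eps\sqrt N\big)\le\eps .
\]
\end{corollary}

Three comments are in order.
\begin{enumerate}
\item Quadrature gives $c_\star\approx1.087$, $\tau^2\approx0.407$ and $\tau^2/c_\star^2\approx0.345$. These values are not used in the proofs.
\item Proposition \ref{prop:state} rests on two inequalities for explicit functions of one and two real variables, stated in \cite{DS} and \cite{Huang}. Shmalo \cite{Shm} verified them in interval arithmetic, in a preprint that has not been refereed. Our results rest on the same verification. A reader who prefers not to rely on it should regard them as conditional on Propositions \ref{prop:state}, \ref{prop:first} and \ref{prop:second}.
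\item We treat zero margin and Gaussian patterns only.
\end{enumerate}

The main intermediate result describes \emph{all} solutions near capacity. Write $R(\sigma,\sigma')=\ip\sigma{\sigma'}/N$. Let $m^k\in\RR^N$ be the $k$th iterate of the message passing algorithm \eqref{eq:amp}, run on $g_1,\dots,g_M$.

\begin{theorem}[Replica symmetry at capacity]\label{thm:geom}
Let $M/N\to\alpha_\star$ and $\eps>0$.
\begin{enumerate}
\item[(a)] There is $c>0$ such that, for large $N$ and with probability at least $1-e^{-cN}$, all $\sigma,\sigma'\in S_M$ satisfy $|R(\sigma,\sigma')-q|<\eps$ or $R(\sigma,\sigma')>1-\eps$.
\item[(b)] For each sufficiently large $k$, with high probability all $\sigma\in S_M$ satisfy $|\ip\sigma{m^k}/N-q|\le\eps$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is centered at the mean, which we locate only as $\E M_N=\alpha_\star N+o(N)$. We expect much more, but have not proved it.

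\begin{conjecture}
$\E M_N=\alpha_\star N+O(\log N)$.
\end{conjecture}

\subsection{Notation}
From now on $\alpha=\alpha_\star$. The constants $c,C>0$ may change from line to line and never depend on $N$. ``With high probability'' (whp) means with probability tending to one as $N\to\infty$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $x_-=\max(-x,0)$. Scalar functions act on vectors coordinatewise. The orthogonal projection onto $v^\perp$ is $\Pi_v$. The $\sigma$-field generated by $g_1,\dots,g_t$ is $\cF_t$, and $G$ is the $M\times N$ matrix with rows $g_1,\dots,g_M$.

\section{Previous Works}

\textbf{Critical windows of random CSP.} The window of random $2$-SAT has width $\Theta(N^{2/3})$ \cite{2SAT}. For $k$-SAT with $k\ge3$, Wilson \cite{Wil} proved a lower bound of order $\sqrt N$. Carenini \cite{Car} recently obtained a polynomial upper bound, and \cite{OAIsat} shows that the $3$-SAT hitting time has variance $\Theta(N)$. For the binary perceptron, sharp threshold sequences are due to Xu \cite{Xu} and Nakajima and Sun \cite{NS}. See \cite{Alt2} for concentration of the margin.

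\medskip
\textbf{Symmetric models.} The symmetric perceptron was introduced in \cite{APZ}, and its threshold was established in \cite{PX,ALS}. Its barycenter vanishes, so $Z_t$ stays close to $\E Z_t$. The results of \cite{Alt,SS} use this fact. Du, Gong, Huang and Li \cite{DGHL} prove central limit theorems for the free energy of perceptrons with even activation, on scales $1$ and $\sqrt{\log N}$. For \eqref{eq:csp}, $Z_t$ is exponentially smaller than its mean near capacity, and these arguments do not apply.

\medskip
\textbf{The capacity.} Ding and Sun \cite{DS} proved the lower bound in Proposition \ref{prop:state} by a second moment computation conditioned on message passing. Huang \cite{Huang} proved the upper bound by a first moment computation in a model with a planted solution of the Thouless--Anderson--Palmer (TAP) equations. The planted model and both rate functions used below are theirs. Huang passes between the true and planted models through the Kac--Rice formula and local concavity of the TAP free energy. We give a different and shorter passage, which counts approximate TAP solutions. The limiting free energy at positive temperature was recently found in \cite{OAIperc}; we do not use it.

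\medskip
\textbf{Adding one constraint.} Studying $\log Z_t$ one constraint at a time goes back to Talagrand \cite{Tal1,Tal2}, and Lemma \ref{lem:moments} adapts his tail estimate. We also use the theorem of Gong and Li \cite{GL} that typical solutions are isolated.

\medskip
\textbf{Spin glasses.} The variance $\tau^2$ is the analogue of the one found by Guerra and Toninelli \cite{GT} for the Sherrington--Kirkpatrick model with a field. Chen, Dey and Panchenko \cite{CDP} write such variances as an integral of the overlap between two correlated systems. Our proof of Lemma \ref{lem:clt} follows that idea.

\section{Preliminaries}

\subsection{Message Passing}
Standard facts about the Mills ratio give $F>0$, $-1/b<F'<0$ and $\sup|F''|<\infty$. The identity $F'(x)=-xF(x)/b-F(x)^2$ and Gaussian integration by parts give
\[
d:=\alpha\E F'(\sh)=-b\psi .
\]
Since $\int\sech^4=4/3$ and $\psi<2.6$, we obtain the de Almeida--Thouless condition:
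\begin{equation}\label{eq:AT}
\kappa_1:=\E\sech^4\sH\le\frac4{3\sqrt{2\pi\psi}},\qquad \kappa_2:=\alpha\E F'(\sh)^2\le\frac{|d|}b=\psi,\qquad \kappa_1\kappa_2<1 .
\end{equation}
Let $(\sH,\sH')$ and $(\sh,\sh')$ be jointly Gaussian pairs with the usual marginals and with covariances $u\in[0,\psi]$ and $r\in[0,q]$. Define
\[
\cP(u)=\E[\tanh\sH\tanh\sH'],\quad \cR(r)=\alpha\E[F(\sh)F(\sh')],\quad \Gamma(r)=\Cov(\ell(\sh),\ell(\sh')).
\]
Then $\cP(0)=0$, $\cP(\psi)=q$, $\cR>0$ and $\cR(q)=\psi$. Differentiating in the covariance gives $0<\cP'\le\kappa_1$, $0<\cR'\le\kappa_2$ and $\alpha\Gamma'=\cR$. So for $s\in[0,1]$ the map $r\mapsto\cP(s\cR(r))$ is a contraction of $[0,q]$. Its fixed point $r(s)$ is Lipschitz in $s$, with $r(0)=0$ and $r(1)=q$.

For $y=(H,h)\in\RR^N\times\RR^M$ we always write $m=\tanh H$ and $n=F(h)$. The TAP equations are $T(y)=0$, where
\[
T(y)=\big(G^\top n-dm-H,\ Gm-bn-h\big).
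\]
Let $\cY_\delta$ be the set of $y$ such that the empirical laws of $H$ and $h$ are within Wasserstein-$2$ distance $\delta$ of the laws of $\sH$ and $\sh$. Starting from $m^0=\sqrt q\,\mathbf 1$ and $n^{-1}=0$, iterate
\begin{equation}\label{eq:amp}
h^k=Gm^k-bn^{k-1},\quad n^k=F(h^k),\quad H^{k+1}=G^\top n^k-dm^k,\quad m^{k+1}=\tanh H^{k+1}.
\end{equation}
Put $y^k=(H^k,h^k)$ for $k\ge1$.

\begin{lemma}[State evolution]\label{lem:se}
Let $M/N\to\alpha$ and $\delta>0$.
\begin{enumerate}
\item For each $k\ge1$, whp $y^k\in\cY_\delta$.
\item For each sufficiently large $k$, whp $|T(y^k)|\le\delta\sqrt N$.
\item Let $G$ and $G'$ each have $(\alpha+o(1))N$ rows, of which $(s\alpha+o(1))N$ are shared and the others are independent. Then $\ip{m^k(G)}{m^k(G')}/N\to r_k(s)$ in probability, where $r_0(s)=q$ and $r_{k+1}(s)=\cP(s\cR(r_k(s)))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By state evolution \cite{BM,Bol} and \eqref{eq:KM}, the coordinates of $H^k$ and $h^k$ are asymptotically Gaussian with variances $\psi$ and $q$. The covariance $\varrho_k$ of $h^k$ and $h^{k+1}$ satisfies $\varrho_0=0$ and $\varrho_{k+1}=\cP(\cR(\varrho_k))$, so $\varrho_k\to q$. The covariance of $H^{k+1}$ and $H^{k+2}$ is $\cR(\varrho_k)\to\psi$. As $T(y^k)=(H^{k+1}-H^k,\,b(n^{k-1}-n^k))$, the first two claims follow.

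For the third, stack the distinct rows of $G$ and $G'$ into one Gaussian matrix. The two runs of \eqref{eq:amp} are the columns of a single matrix-valued iteration, in which $F$ is multiplied by the indicator that the row belongs to $G$, respectively $G'$. State evolution applies to such iterations \cite{JM,GB}. Only shared rows contribute to the covariance of $H^{k+1}(G)$ and $H^{k+1}(G')$, which is therefore $s\cR(r_k(s))$.
\end{proof}

\subsection{First Moment}
Let $f=(\sH,\tanh\sH)$, and let $\mathcal K=\{\E[f\Lambda(\sH)]:|\Lambda|\le1\}\subset\RR^2$. For $a=(a_1,a_2)$ put
\begin{equation}\label{eq:ent1}
\Ent_1(a)=\inf_{\beta\in\RR^2}\big\{\E\log(2\cosh\ip\beta f)-\ip\beta a\big\},
\end{equation}
which equals $-\infty$ outside $\mathcal K$. On $\mathcal K$ we have $a_2^2<q$, and we define
\[
\cS_1(a)=\Ent_1(a)+\inf_{s\ge0}\bigg\{\frac{s^2\psi}2+\alpha\E\log\Psi\bigg(sF(\sh)-\frac{a_2\sh/q+a_1F(\sh)/\psi}{\sqrt{1-a_2^2/q}}\bigg)\bigg\}.
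\]
At $a_\star=(\psi b,q)$ the infimum in \eqref{eq:ent1} is attained at $\beta=(1,0)$. Hence \eqref{eq:KM} gives
\begin{equation}\label{eq:zero}
\Ent_1(a_\star)=\E\log(2\cosh\sH)-\psi b=-\frac{\psi b}2-\alpha\E\ell(\sh).
\end{equation}

\begin{proposition}[Huang's condition; {\cite[Sections 5--6]{Shm}}]\label{prop:first}
We have $\cS_1(a)<0$ for all $a\in\mathcal K\setminus\{a_\star\}$.
\end{proposition}

The conclusion stated in \cite{Shm} is $\cS_1\le0$, so we explain why the proof there gives the strict form. Outside a small star-shaped neighborhood of $a_\star$, strict inequality is what is certified. On each ray of the star, $\cS_1$ is bounded by a function whose value and derivative vanish at $a_\star$, and \cite[Lemma 6.1]{Shm} proves that this function is concave. That proof passes through the matrix inequality
\[
\E\big[ff^\top\sech^2\ip\beta f\big]\preceq\E\big[ff^\top\max_{\beta'\in\mathcal L}\sech^2\ip{\beta'}f\big],
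\]
where $\beta\ne0$ is the minimizer in \eqref{eq:ent1} and lies in the interior of the region $\mathcal L$. Since $\ip\beta f\ne0$ almost surely, the maximum almost surely exceeds $\sech^2\ip\beta f$. So the matrix inequality is strict, and so is the concavity.

\subsection{Second Moment}
Given $\sh$, let $\sx$ have the law $\mathcal N(\sh,b)$ conditioned to be nonnegative, and put $\bar\sx=\sh+bF(\sh)$. Consider couplings of $\sH$ with two signs $\mathsf s,\mathsf s'$ such that
\begin{equation}\label{eq:coupling}
\E[\mathsf s\mid\sH]=\E[\mathsf s'\mid\sH]=\tanh\sH,\qquad \E[\mathsf s\mathsf s']=q+b\lambda .
\end{equation}
They exist for $\lambda$ in an interval $[\lambda_{\min},1]$ with $\lambda_{\min}>-1$. Let $\Ent_2(\lambda)$ be the largest conditional entropy of $(\mathsf s,\mathsf s')$ given $\sH$ among them. For $\lambda\in[\lambda_{\min},1)$ put
\[
\cS_2(\lambda)=\Ent_2(\lambda)-\Ent_1(a_\star)+\inf_{s\in\RR}\bigg\{\frac{s^2\psi}2+\alpha\E\log\Psi\bigg(sF(\sh)-\frac{\lambda\sx+(1-\lambda)\bar\sx}{\sqrt{b(1-\lambda^2)}}\bigg)\bigg\}.
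\]
This is the function $\mathscr S_\star=\mathscr H+\mathscr P+\mathscr A$ of \cite{DS}. Their $\mathscr H$ is $\Ent_2-2\Ent_1(a_\star)$. After an affine change of the variable $s$, and using \eqref{eq:zero}, their $\mathscr P+\mathscr A$ is the infimum above plus $\Ent_1(a_\star)$.

\begin{proposition}[Ding and Sun's condition; {\cite[Sections 4 and 7]{Shm}}]\label{prop:second}
We have $\cS_2(\lambda)<0$ for all $\lambda\in[\lambda_{\min},1)\setminus\{0\}$.
\end{proposition}

\subsection{Freezing}
For $\delta_0>0$, let $\rho_t$ be the fraction of $\sigma\in S_t$ for which some other $\sigma'\in S_t$ has $R(\sigma,\sigma')\ge1-\delta_0$. Set $\rho_t=0$ if $S_t$ is empty.

\begin{proposition}[Gong and Li \cite{GL}]\label{prop:freeze}
There are $\delta_0,c>0$ such that $\E\rho_t\le e^{-c\sqrt N}$ for all large $N$ and all $N/4\le t\le N$.
\end{proposition}

Uniformity in $t$ comes from \cite[Proposition 2.2]{GL}. One constraint separates two vertices at Hamming distance $j$ with probability at least $\frac2\pi\sqrt{j/N}$, so that proposition bounds $\E\rho_t$ by $3\sqrt t\sum_{1\le j\le\delta_0N/2}\binom Nj e^{-t\sqrt{j/N}/\pi}$. We fix $\delta_0$ from now on. If $\mu_t$ is the uniform measure on a nonempty $S_t$, then
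\begin{equation}\label{eq:atoms}
\mu_t^{\otimes2}(R\ge1-\delta_0)\le Z_t^{-1}+\rho_t .
\end{equation}

\section{Moment Method in the Planted Model}

This section proves Theorem \ref{thm:geom}. Throughout, $M/N\to\alpha$. For deterministic $y\in\cY_\delta$, define the \emph{planted matrix}
\[
G_y=\Pi_nG\,\Pi_m+\frac{hm^\top}{qN}+\frac{nH^\top}{\psi N}.
\]
Call $\sigma$ a \emph{$\delta$-solution} of a matrix $A$ if $|(A\sigma)_-|\le\delta\sqrt N$. Put $\mathcal I_\eps=[-1,1-\eps]\setminus(q-\eps,q+\eps)$.

\begin{proposition}[Planted model]\label{prop:planted}
For every $\eps>0$ there are $\delta,c>0$ such that the following holds for large $N$ and all $y\in\cY_\delta$. With probability at least $1-e^{-cN}$, all $\delta$-solutions $\sigma,\sigma'$ of $G_y$ satisfy $|\ip\sigma m/N-q|\le\eps$ and $R(\sigma,\sigma')\notin\mathcal I_\eps$.
\end{proposition}

\begin{proposition}[Transfer]\label{prop:transfer}
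Let $\delta,c>0$. For $y\in\cY_\delta$ let $\mathcal B_y$ be an event determined by $G_y$ and jointly measurable in $(G,y)$. Suppose that $\PP(\mathcal B_y)\le e^{-cN}$ for all large $N$ and all such $y$. Then for each sufficiently large $k$, whp there is $y\in\cY_\delta$ such that
\[
|y-y^k|\le\delta\sqrt N,\qquad \|G-G_y\|\le\delta,\qquad \mathcal B_y\text{ does not occur}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Take $\delta,c$ from Proposition \ref{prop:planted} applied with $\eps/2$, and let $\mathcal B_y$ be the event that its conclusion fails. Apply Proposition \ref{prop:transfer} with $\min(\delta,\eps)/2$ in place of $\delta$. For the resulting $y$, every $(\delta/2)$-solution of $G$ is a $\delta$-solution of $G_y$, and $|m-m^k|\le\eps\sqrt N/2$. This proves (b). It also shows that whp
\[
\min_{R(\sigma,\sigma')\in\mathcal I_\eps}\max\{|(G\sigma)_-|,|(G\sigma')_-|\}\ge\delta\sqrt N/2 .
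\]
The left side is a $1$-Lipschitz function of the standard Gaussian matrix $\sqrt NG$. By concentration about the median, it vanishes with probability at most $e^{-\delta^2N/8}$. This proves (a).
\end{proof}

\subsection{Proof of Proposition \ref{prop:planted}}
All the probability estimates come from one lemma.

\begin{lemma}\label{lem:tilt}
Let $h,u\in\RR^M$ be deterministic and $n=F(h)$. Suppose that $|n|^2/N\to\psi$ and that the empirical law of $(h_i,u_i)$ converges weakly to the law of a pair $(\sh,\mathsf u)$. Let $\xi$ be standard Gaussian in $\RR^M$, and put $w=\Pi_n\xi-u$. Then for $\delta_N\to0$, $s\in\RR$ and bounded Lipschitz $\phi:\RR^2\to\RR$,
\begin{multline*}
\limsup_N\frac1N\log\E\Big[e^{\sum_i\phi(h_i,w_i)};\ |w_-|\le\delta_N\sqrt N\Big]\\
\le\frac{s^2\psi}2+\alpha\E\log\int_0^\infty e^{\phi(\sh,z)}\varphi\big(z+\mathsf u+sF(\sh)\big)\,dz .
\end{multline*}
For $\phi=0$ the integral is $\Psi(\mathsf u+sF(\sh))$.
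\end{lemma}

\begin{proof}
The component of $\xi$ along $n$ is independent of $w$. At the cost of a factor $2$, we may restrict to the event that it has length at most $1$. On this event $w'=\xi-u$ is within distance $1$ of $w$, and $|\ip n\xi|\le|n|$. So for each fixed $K>0$ the expectation is at most
\begin{multline*}
e^{o(N)}\,\E\prod_i e^{\phi(h_i,w'_i)-K(w'_i)_-^2-sn_i\xi_i}\\
=e^{o(N)+s^2|n|^2/2}\prod_i\int_\RR e^{\phi(h_i,z)-Kz_-^2}\varphi(z+u_i+sn_i)\,dz .
\end{multline*}
The logarithm of the last integral is a continuous function of $(h_i,u_i)$ and is bounded above. Apply the portmanteau theorem, and then let $K\to\infty$ by monotone convergence.
\end{proof}

If Proposition \ref{prop:planted} fails, then along a subsequence there are $\delta_N\to0$ and $y\in\cY_{\delta_N}$ for which the bad event has probability $e^{-o(N)}$. Fix such sequences. Call a $\delta_N$-solution of $G_y$ a \emph{near-solution}. Call a sequence of events \emph{negligible} if $\limsup N^{-1}\log\PP<0$. It suffices to show that the bad event is negligible. We pass to further subsequences without comment.

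For a vertex $\sigma$, put $a(\sigma)=(\ip\sigma H,\ip\sigma m)/N$ and $v(\sigma)=|\Pi_m\sigma|^2/N$. Then
\begin{equation}\label{eq:field}
G_y\sigma=\frac{a_2(\sigma)}q\,h+\frac{a_1(\sigma)}\psi\,n+\sqrt{v(\sigma)}\,\Pi_n\xi,\qquad \xi=\frac{G\,\Pi_m\sigma}{\sqrt{v(\sigma)}},
\end{equation}
and $\xi$ is standard Gaussian. If $a(\sigma)\to a$, then $v(\sigma)\to1-a_2^2/q$. Lemma \ref{lem:tilt} holds along every sequence, so the bounds we draw from it are uniform over the sets of vertices considered.

\medskip
\emph{Step 1: for each $\eta>0$, the existence of a near-solution with $|a(\sigma)-a_\star|>\eta$ is negligible.}
Suppose not. The possible values of $a(\sigma)$ are covered by $O(N^2)$ squares of side $1/N$. So with probability $e^{-o(N)}$ there is a near-solution in a deterministic set $\mathcal A_N$ on which $a(\sigma)$ converges uniformly to some $a\ne a_\star$. Summing $e^{N\ip\beta{a(\sigma)}}$ over the cube and optimizing over $\beta$ gives
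\begin{equation}\label{eq:count}
\limsup N^{-1}\log|\mathcal A_N|\le\Ent_1(a).
\end{equation}
In particular $a\in\mathcal K$. By \eqref{eq:field} and Lemma \ref{lem:tilt} with $\phi=0$, the expected number of near-solutions in $\mathcal A_N$ has exponential rate at most $\cS_1(a)$. This is negative by Proposition \ref{prop:first}, a contradiction.

\medskip
\emph{Step 2: near-solutions have the typical profile.}
Let $\eta>0$, and let $\phi_1:\RR\to\RR$ and $\phi_2:\RR^2\to\RR$ be Lipschitz with compact support. We claim that the existence of a near-solution satisfying either of
\begin{equation}\label{eq:atyp}
\frac1N\sum_j\phi_1(H_j)(\sigma_j-m_j)>\eta,\qquad \frac1M\sum_i\phi_2\big(h_i,(G_y\sigma)_i\big)>\E\phi_2(\sh,\sx)+\eta
\end{equation}
is negligible. If not, Step 1 and a diagonal argument show that with probability $e^{-o(N)}$ there is such a near-solution in a set $\mathcal A_N$ on which $a(\sigma)\to a_\star$ uniformly.

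For $\sigma\in\mathcal A_N$ we have $G_y\sigma=\sqrt{v(\sigma)}\,w$ with $v(\sigma)\to b$ and $\mathsf u=-\bar\sx/\sqrt b$. Take $s=\sqrt b$, so that $\mathsf u+sF(\sh)=-\sh/\sqrt b$. Take $\phi(h,z)=\theta\phi_2(h,\sqrt b\,z)$ with $\theta\ge0$. By \eqref{eq:zero} and Hoeffding's lemma, the bound in Lemma \ref{lem:tilt} is
\[
-\Ent_1(a_\star)+\alpha\E\log\E\big[e^{\theta\phi_2(\sh,\sx)}\mid\sh\big]\le-\Ent_1(a_\star)+\alpha\theta\,\E\phi_2(\sh,\sx)+C\theta^2 .
\]
With $\theta=0$ this gives
\begin{equation}\label{eq:one}
\PP(\sigma\text{ is a near-solution})\le e^{-N\Ent_1(a_\star)+o(N)}.
\end{equation}
With $\theta>0$ small, it shows that imposing the second inequality of \eqref{eq:atyp} lowers this bound by a factor $e^{-cN}$. Together with \eqref{eq:count}, this rules out the second inequality.

For the first inequality, consider the product measure proportional to $e^{\ip H\sigma}$. It has mean $m$, and it gives each point of $\mathcal A_N$ mass $e^{-N\Ent_1(a_\star)+o(N)}$. By Hoeffding's inequality, at most $e^{N\Ent_1(a_\star)-cN}$ points of $\mathcal A_N$ satisfy the first inequality. Now \eqref{eq:one} rules this out too.

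\medskip
\emph{Step 3: the existence of two near-solutions with $R(\sigma,\sigma')\in\mathcal I_\eps$ is negligible.}
Suppose not. The overlap takes at most $N+1$ values. Apply Steps 1 and 2 to a countable dense family of test functions, and diagonalize. We find that with probability $e^{-o(N)}$ there is a pair of near-solutions with the following properties, each holding at a deterministic rate:
\begin{enumerate}
\item[(i)] $R(\sigma,\sigma')\to q+b\lambda\in\mathcal I_\eps$ for some fixed $\lambda$, and $a(\sigma),a(\sigma')\to a_\star$;
\item[(ii)] the empirical laws of $(H_j,\sigma_j)$ and $(H_j,\sigma'_j)$ converge weakly to that of $(\sH,\mathsf s)$, where $\E[\mathsf s\mid\sH]=\tanh\sH$;
\item[(iii)] with $x=G_y\sigma$, the empirical law of $(h_i,x_i)$ converges weakly to that of $(\sh,\sx)$.
\end{enumerate}
Conditions (i) and (ii) do not involve $G$. Under them, every limit point of the empirical law of $(H_j,\sigma_j,\sigma'_j)$ satisfies \eqref{eq:coupling}. Hence $\lambda\in[\lambda_{\min},1)\setminus\{0\}$. By the method of types, the number of pairs satisfying (i) and (ii) is at most $e^{N\Ent_2(\lambda)+o(N)}$.

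Fix such a pair, and let $\xi,\xi'$ be the corresponding vectors in \eqref{eq:field}. Then $\xi'=\lambda_N\xi+(1-\lambda_N^2)^{1/2}\xi''$, where $\xi''$ is standard Gaussian and independent of $\xi$, and $\lambda_N\to\lambda$. Eliminating $\Pi_n\xi$ from \eqref{eq:field} gives, up to errors $o(1)$ in the scalar coefficients,
\[
G_y\sigma'=\lambda x+(1-\lambda)(h+bn)+\sqrt{b(1-\lambda^2)}\,\Pi_n\xi'' .
\]
Condition on any $\xi$ for which (iii) holds, and apply Lemma \ref{lem:tilt} to $\xi''$ with $\phi=0$. The conditional probability that $\sigma'$ is a near-solution has exponential rate at most the infimum in the definition of $\cS_2(\lambda)$. Multiply by \eqref{eq:one} and by the number of pairs. The expected number of pairs of near-solutions satisfying (i)--(iii) has rate at most $\cS_2(\lambda)$. This is negative by Proposition \ref{prop:second}, a contradiction.

Steps 1 and 3 prove the proposition. \qed

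\subsection{Proof of Proposition \ref{prop:transfer}}
We count approximate TAP solutions with the weight
\[
\omega(y)=(2\pi\eps^2)^{-(M+N)/2}\exp\big(-|T(y)|^2/2\eps^2\big).
\]
We will show that the expected total weight is matched, to exponential order, by the weight of a neighborhood of $y^k$. The parameters are chosen in this order: $\delta'<\delta$ and $\eta$ small, then $\eps$ small, then $k$ large.

\medskip
\emph{The expected weight.} The number $\E\omega(y)$ is the density of $(G^\top n+\eps\zeta,\,Gm+\eps\zeta')$ at the point $(H+dm,\,h+bn)$, where $\zeta,\zeta'$ are independent standard Gaussian vectors. The vectors $G^\top n+\eps\zeta$ and $\Pi_n(Gm+\eps\zeta')$ are independent. They are isotropic in $\RR^N$ and in $n^\perp$, with variances $\psi'=|n|^2/N+\eps^2$ and $q'=|m|^2/N+\eps^2$. The one remaining coordinate has conditional density at most $1/\eps$. Therefore
\[
\E\omega(y)\le\eps^{-1}(2\pi\psi')^{-N/2}(2\pi q')^{-(M-1)/2}\exp\Big(-\frac{|H+dm|^2}{2\psi'}-\frac{|\Pi_nh|^2}{2q'}\Big).
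\]
Uniformly on $\cY_{\delta'}$, and up to errors that vanish as $N\to\infty$ and then $\delta'\to0$,
\begin{equation}\label{eq:ips}
\frac{|m|^2}N=q,\quad\frac{|n|^2}N=\psi,\quad\frac{|H|^2}N=\psi,\quad\frac{|h|^2}N=\alpha q,\quad\frac{\ip Hm}N=\psi b,\quad\frac{\ip hn}N=qd .
\end{equation}
So, up to errors that also vanish with $\eps$, the exponent is $-N/2$ times
\[
\Big(1+2bd+\frac{qd^2}\psi\Big)+\Big(\alpha-\frac{qd^2}\psi\Big)=1+\alpha+2bd .
\]
The set $\cY_{\delta'}$ lies in a product of two balls, whose volume is at most $(2\pi e(\sqrt\psi+\delta')^2)^{N/2}(2\pi e(\sqrt q+\delta')^2)^{M/2}$. For small $\delta'$ and $\eps$ we conclude that $\int_{\cY_{\delta'}}\E\omega(y)\,dy\le e^{N(-bd+c/4)}$.

The weight $\omega(y)$ depends only on $Gm$ and $G^\top n$, so it is independent of $G_y$. By Fubini's theorem and Markov's inequality, whp
\begin{equation}\label{eq:upper}
\int_{\cY_{\delta'}}\omega(y)\mathbf 1_{\mathcal B_y}\,dy\le e^{N(-bd-c/2)} .
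\end{equation}

\medskip
\emph{The weight near $y^k$.} Define the symmetric matrices
\[
W=\begin{pmatrix}0&G^\top\\G&0\end{pmatrix},\qquad B=\diag(dI_N,bI_M),\qquad D(y)=\diag(\sech^2H,F'(h)).
\]
Then $T(y)=(W-B)(m,n)-y$. With $D=D(y^k)$, the Jacobian of $T$ at $y^k$ is $A=(W-B)D-I$. Put $J=A^\top A+\eta^2D^2$ for $\eta\in(0,1)$. Whp $\|G\|\le3$. In that case every vector $z$ satisfies $|z|\le|Az|+C|Dz|$, so
\begin{equation}\label{eq:Jlower}
J\succeq\eta^2I/C .
\end{equation}
The next lemma is proved in the appendix.

\begin{lemma}[Determinant]\label{lem:det}
For every $\theta>0$ there is $\eta\in(0,1)$ such that for each $k\ge1$, whp $\frac12\log\det J\le N(bd+\theta)$.
\end{lemma}

Fix $\eta$ from this lemma with $\theta=c/8$, and take $\eps\le\eta^2$. By Lemma \ref{lem:se}, for large $k$ we have whp $|T(y^k)|\le\eps^2\sqrt N$ and $y^k\in\cY_{\delta'/2}$. Fix such a $G$, and let $z\sim\mathcal N(0,\eps^2J^{-1})$. By \eqref{eq:Jlower} and Markov's inequality, $z$ lies with probability at least $1/2$ in the set $\mathcal U$ on which
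\[
|z|\le C\eps\sqrt N/\eta,\qquad\Big(\sum_iz_i^4\Big)^{1/2}\le C\eps^2\sqrt N/\eta^2,\qquad|Az|\le C\eps\sqrt N .
\]
The second derivatives of $\tanh$ and $F$ are bounded. So Taylor's formula gives $|T(y^k+z)-Az|\le C\eps^2\sqrt N/\eta^2$ on $\mathcal U$, and hence
\[
|T(y^k+z)|^2\le\ip z{Jz}+CN\eps^3/\eta^2,\qquad|T(y^k+z)|\le C\eps\sqrt N .
\]
Comparing $\omega$ with the density of $z$, we get for small $\eps$ that whp
\begin{equation}\label{eq:lower}
\int_{y^k+\mathcal U}\omega(y)\,dy\ge\tfrac12(\det J)^{-1/2}e^{-CN\eps/\eta^2}\ge e^{N(-bd-c/4)} .
\end{equation}

For small $\eps$, every $y\in y^k+\mathcal U$ lies in $\cY_{\delta'}$ and satisfies $|y-y^k|\le\delta\sqrt N$. By \eqref{eq:upper} and \eqref{eq:lower}, the event $\mathcal B_y$ fails for one of these $y$. Finally, $E=G-G_y$ satisfies $\Pi_nE\,\Pi_m=0$, so
\[
\|E\|\le|Em|/|m|+|E^\top n|/|n| .
\]
By \eqref{eq:ips}, $(E^\top n,Em)$ differs from $T(y)$ by a vector whose length is an arbitrarily small multiple of $\sqrt N$ when $\delta'$ is small. Thus $\|E\|\le\delta$ for small $\delta'$ and $\eps$. \qed

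\section{Critical Window}

\subsection{Sketch of Theorem \ref{thm:main}}
Theorem \ref{thm:geom} and freezing say that, while solutions are plentiful, two random solutions $\sigma,\sigma'$ have $\sigma-m^k$ and $\sigma'-m^k$ nearly orthogonal to each other and to $m^k$. A new constraint $g$ then changes $\log Z_t$ by about $\ell(\ip g{m^k})$. We use this twice.

First, the entropy falls at rate $c_\star$ until the solutions run out. So the capacity is an affine function of the entropy at a slightly earlier time, up to an error $o(\sqrt N)$.

Second, the same approximation describes the increments of the Doob martingale of the entropy. Their conditional variances depend only on the overlap of $m^k$ between two instances that share some constraints, and state evolution computes this overlap.

In both uses an error $o(1)$ per constraint is enough. This is why the macroscopic Theorem \ref{thm:geom} yields information on the scale $\sqrt N$.

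\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:entropy}}
Set
\[
L=N^{1/4},\qquad X_t=\log(Z_t+e^L),\qquad\Delta_t=X_t-X_{t+1}\ge0 .
\]

\begin{lemma}[Increments are bounded]\label{lem:moments}
For each $p\ge2$ and large $N$ we have $\|\Delta_t\|_{L^p}\le C_p$ for $N/4\le t\le N$, and
\begin{equation}\label{eq:conc}
\|X_t-\E X_t\|_{L^p}\le C_p\sqrt N\qquad\text{for }N/2\le t\le N .
\end{equation}
\end{lemma}

\begin{lemma}[One new constraint]\label{lem:cavity}
Let $t/N\to\alpha$, and let $m^k$ be computed from $g_1,\dots,g_t$. Then
\[
\lim_{k\to\infty}\limsup_{N\to\infty}\E\Big[\big(\Delta_t+\ell(\ip{g_{t+1}}{m^k})\big)^2;\ Z_t\ge e^{2L}\Big]=0 .
\]
\end{lemma}

\begin{lemma}[The entropy is Gaussian]\label{lem:clt}
We have $\tau^2>0$. If $M/N\to\alpha$ and $Z_M\ge e^{2L}$ whp, then $(X_M-\E X_M)/\sqrt N\to\mathcal N(0,\tau^2)$ in distribution.
\end{lemma}

\begin{lemma}[Extinction]\label{lem:end}
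If $M/N\to\alpha$ and $\E X_M=O(\sqrt N)$, then for every $\eps>0$,
\[
\PP\big(|M_N-M-X_M/c_\star|>\eps\sqrt N,\ Z_M\ge e^{2L}\big)\to0 .
\]
\end{lemma}

The lemmas are proved in the next subsection. We also use the first moment bound
\begin{equation}\label{eq:markov}
\PP(M_N\ge t+j\mid\cF_t)\le2^{-j}Z_t ,
\end{equation}
which remains valid when $t$ is a stopping time. In particular, if $j\to\infty$ and $M_N\ge t+j$ whp, then $Z_t\ge2^{j/2}$ whp.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M(K)$ be the largest $t\le N$ with $\E X_t\ge K\sqrt N$. For fixed $\alpha'<\alpha$, Proposition \ref{prop:state} and \eqref{eq:markov} show that $\E X_{\lfloor\alpha'N\rfloor}$ is of order $N$. For fixed $\alpha'\in(\alpha,1)$ we have $X_{\lfloor\alpha'N\rfloor}=L$ whp, so its mean is at most $C\sqrt N$ by \eqref{eq:conc}. Hence there is a constant $K_0$ such that, whenever $K_0\le K=o(\sqrt N)$,
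\[
\frac{M(K)}N\to\alpha,\qquad\E X_{M(K)}=K\sqrt N+O(1),\qquad\PP\big(Z_{M(K)}<e^{2L}\big)\le\frac C{K^2}\le\frac12 .
\]
The last two statements use Lemma \ref{lem:moments} and Chebyshev's inequality.

Lemma \ref{lem:end} applies to $M(K)$ for each fixed $K\ge K_0$. So if $K_N\to\infty$ slowly enough and $M=M(K_N)$, then $Z_M\ge e^{2L}$ whp and
\begin{equation}\label{eq:affine}
M_N=M+X_M/c_\star+o_\PP(\sqrt N).
\end{equation}
Put $u_N=M+\E X_M/c_\star$. By Lemma \ref{lem:clt}, $(M_N-u_N)/\sqrt N\to\mathcal N(0,\tau^2/c_\star^2)$ in distribution.

It remains to bound moments. Let $t_0=M(K_0)$. By \eqref{eq:markov} and \eqref{eq:conc}, for $j\ge\sqrt N$,
\[
\PP(M_N\ge t_0+j)\le\PP(X_{t_0}\ge j/2)+2^{-j}e^{j/2}\le C_p(\sqrt N/j)^p .
\]
For the lower tail, note that $\E[Z_{t+1}\mid\cF_t]=Z_t/2$. By Jensen's inequality, $\E[\Delta_t\mid\cF_t]\ge1/2$ on $\{Z_t\ge e^{2L}\}$. This event has probability at least $1/2$ for $t\le t_0$, so $\E X_{t_0-j}\ge L+j/4$. If $t_0-j\ge N/2$, then \eqref{eq:conc} gives
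\[
\PP(M_N<t_0-j)=\PP(X_{t_0-j}=L)\le C_p(\sqrt N/j)^p .
\]
By monotonicity the same bound holds for all $j\le t_0$, with a larger constant, because $t_0-N/2\ge N/4$.

Thus $(M_N-t_0)/\sqrt N$ is bounded in every $L^p$. Tightness forces $u_N-t_0=O(\sqrt N)$, so all moments of $(M_N-u_N)/\sqrt N$ converge. In particular $u_N=\E M_N+o(\sqrt N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Theorem \ref{thm:main}, $M_N\ge M+\sqrt N$ whp. So $Z_M\ge e^{2L}$ whp by \eqref{eq:markov}. Now apply Lemma \ref{lem:clt}, noting that $0\le X_M-\log(1+Z_M)\le L$.
\end{proof}

\subsection{Proofs of Lemmas}
When $Z_t>0$, let $\theta_t=Z_{t+1}/Z_t$ be the fraction of solutions that survive the next constraint. Then
\begin{equation}\label{eq:Delta}
\Delta_t=\log\frac{1+e^L/Z_t}{\theta_t+e^L/Z_t}\le\log\frac1{\theta_t}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
If $Z_t\le e^{L/2}$, then $\Delta_t\le e^{-L/2}$. By Proposition \ref{prop:freeze}, $\PP(\rho_t>e^{-L/2})\le e^{-L}$. So condition on $\cF_t$, and assume that $Z_t>e^{L/2}$ and $\rho_t\le e^{-L/2}$.

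Sample $j\ge2$ points independently from $\mu_t$. By \eqref{eq:atoms}, their pairwise overlaps are all below $1-\delta_0$, except with probability $j^2e^{-L/2}$. In that case Slepian's inequality bounds the probability that $g_{t+1}$ excludes all of them by
\[
\PP\Big(\sqrt{1-\delta_0}\,\xi_0+\sqrt{\delta_0}\max_{1\le i\le j}\xi_i<0\Big)\le\PP\Big(\max_{1\le i\le j}\xi_i\le\sqrt{\log j}\Big)+\Psi\big(\sqrt{\delta_0\log j}\big)\le Cj^{-c},
\]
where the $\xi_i$ are independent standard Gaussians. Given $g_{t+1}$, all $j$ points are excluded with probability $(1-\theta_t)^j$, which is at least $1/4$ if $\theta_t\le1/j$. Therefore
\[
\PP(\theta_t\le1/j\mid\cF_t)\le Cj^{-c}+4j^2e^{-L/2}.
\]
Taking $j=\lfloor e^x\rfloor$ and using \eqref{eq:Delta}, we get $\PP(\Delta_t\ge x)\le Ce^{-cx}$ for $1\le x\le L/6$. Since $\Delta_t\le N$ always, every moment of $\Delta_t$ is bounded.

Now let $N/2\le M\le N$. Let $X^{(i)}$ be the value of $X_M$ after the $i$th constraint is deleted, and let $\Delta^{(i)}=X^{(i)}-X_M$. Then $\Delta^{(i)}$ has the law of $\Delta_{M-1}$, and $X^{(i)}$ does not depend on $g_i$. So the Doob martingale of $X_M$ has increments
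\begin{equation}\label{eq:doob}
Y_i=\E[X_M\mid\cF_i]-\E[X_M\mid\cF_{i-1}]=\E[\Delta^{(i)}\mid\cF_{i-1}]-\E[\Delta^{(i)}\mid\cF_i].
\end{equation}
These are bounded in every $L^p$, and Burkholder's inequality gives \eqref{eq:conc}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cavity}]
Write $g=g_{t+1}$ and $w=\ip g{m^k}$. Expanding the square,
\[
\E\big[(\theta_t-e^{\ell(w)})^2\mid\cF_t\big]=\iint\Xi\Big(R(\sigma,\sigma'),\frac{\ip\sigma{m^k}}N,\frac{\ip{\sigma'}{m^k}}N,\frac{|m^k|^2}N\Big)\,d\mu_t(\sigma)\,d\mu_t(\sigma').
\]
Here $\Xi$ is the expectation over $g$ of $(\mathbf 1_{\ip g\sigma\ge0}-e^{\ell(w)})(\mathbf 1_{\ip g{\sigma'}\ge0}-e^{\ell(w)})$. It is a bounded continuous function of the four covariances shown. It vanishes at $(q,q,q,q)$, because in that case $\ip g\sigma$ and $\ip g{\sigma'}$ are independent given $w$, each with law $\mathcal N(w,b)$.

Consider the limit $N\to\infty$ followed by $k\to\infty$, on the event $\{Z_t\ge e^{2L}\}$. By Theorem \ref{thm:geom}, Lemma \ref{lem:se}, Proposition \ref{prop:freeze} and \eqref{eq:atoms}, all four arguments of $\Xi$ tend to $q$ in probability. Hence $\theta_t-e^{\ell(w)}\to0$ in probability. The variable $w$ is tight and $e^L/Z_t\to0$, so \eqref{eq:Delta} gives $\Delta_t+\ell(w)\to0$ in probability. Both terms are bounded in $L^4$, by Lemma \ref{lem:moments} and the bound $|\ell(w)|\le C(1+w^2)$. So the convergence holds in $L^2$.
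\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clt}]
The increments \eqref{eq:doob} have bounded fourth moments. By the martingale central limit theorem \cite[Corollary 3.1]{HH}, it suffices to prove that
\begin{equation}\label{eq:qv}
\frac1N\sum_{i\le M}\E[Y_i^2\mid\cF_{i-1}]\to\tau^2\quad\text{in }L^1 .
\end{equation}
Let $m^{k,i}$ be the output of \eqref{eq:amp} on $G$ with row $i$ deleted, and put
\begin{equation}\label{eq:Yk}
Y_i^k=\E\big[\ell(\ip{g_i}{m^{k,i}})\mid\cF_i\big]-\E\big[\ell(\ip{g_i}{m^{k,i}})\mid\cF_{i-1}\big].
\end{equation}
The rows are exchangeable, and $Z_{M-1}\ge e^{2L}$ whp. So Lemmas \ref{lem:moments} and \ref{lem:cavity} give
\begin{equation}\label{eq:approx}
\lim_{k\to\infty}\limsup_{N\to\infty}\max_{i\le M}\|Y_i-Y_i^k\|_{L^2}=0 .
\end{equation}

Let $\tilde m^{k,i}$ be computed like $m^{k,i}$, after rows $i+1,\dots,M$ are resampled. Given $\cF_{i-1}$, the vectors $m^{k,i}$ and $\tilde m^{k,i}$ are independent and identically distributed, and they are independent of $g_i$. By bilinearity of covariance,
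\[
\E[(Y_i^k)^2\mid\cF_{i-1}]=\E\Big[\Cov_{g}\big(\ell(\ip g{m^{k,i}}),\,\ell(\ip g{\tilde m^{k,i}})\big)\Bigm|\cF_{i-1}\Big],
\]
where the covariance is over a fresh pattern $g$. It is a bounded continuous function of the normalized Gram matrix of the two vectors. If $i=\lceil sM\rceil$ with $s\in(0,1)$, Lemma \ref{lem:se} shows that the right side tends to $\Gamma(r_k(s))$ in $L^1$. By dominated convergence in $s$,
\[
\frac1N\sum_{i\le M}\E[(Y_i^k)^2\mid\cF_{i-1}]\to\alpha\int_0^1\Gamma(r_k(s))\,ds\quad\text{in }L^1 .
\]
Now let $k\to\infty$. By \eqref{eq:approx}, the left side of \eqref{eq:qv} converges in $L^1$ to $\alpha\int_0^1\Gamma(r(s))\,ds$. This is positive, because $r(s)>0$ for $s>0$ and $\Gamma$ is strictly increasing with $\Gamma(0)=0$.

To evaluate the integral, put $u(s)=s\cR(r(s))$. Then $r(s)=\cP(u(s))$, $u(0)=0$ and $u(1)=\psi$. Using $\alpha\Gamma'=\cR$ and integrating by parts twice,
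\[
\alpha\int_0^1\Gamma(r(s))\,ds=\alpha\Gamma(q)-\int_0^1u(s)r'(s)\,ds=\alpha\Gamma(q)-q\psi+\int_0^\psi\cP(u)\,du .
\]
Here $\Gamma(q)=\Var(\ell(\sh))$. Also $\cP(u)$ is the derivative in $u$ of $\Cov(\log\cosh\sH,\log\cosh\sH')$, so the last integral is $\Var(\log\cosh\sH)$. The total is $\tau^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:end}]
By Lemma \ref{lem:se}, $\E[\ell(\ip{g_{t+1}}{m^k})\mid\cF_t]\to-c_\star$ in $L^1$ when $t/N\to\alpha$. With Lemma \ref{lem:cavity}, this gives
\begin{equation}\label{eq:drift}
\E\Big[\big|\E[\Delta_t\mid\cF_t]-c_\star\big|;\ Z_t\ge e^{2L}\Big]\to0 .
\end{equation}
This holds along every such sequence $t$. So for fixed $K$ it holds uniformly over $M\le t\le t_K:=M+\lceil K\sqrt N\rceil$.

Let $t_*$ be the first $t\ge M$ with $Z_t<e^{2L}$. Consider
\[
\sum_{M\le t<t_K}\mathbf 1_{t<t_*}(\Delta_t-c_\star)=X_M-X_{t_*\wedge t_K}-c_\star(t_*\wedge t_K-M).
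\]
The martingale part of the left side has $L^2$ norm $O(N^{1/4})$, by Lemma \ref{lem:moments}. Its predictable part has $L^1$ norm $o(\sqrt N)$, by \eqref{eq:drift}. So the right side is $o_\PP(\sqrt N)$.

Since $X\ge0$ and $\E X_M=O(\sqrt N)$, it follows that $\limsup_N\PP(t_*\ge t_K)\le C/K$. Also $0\le X_{t_*}\le2L+1$. Letting $K\to\infty$ gives $t_*-M=X_M/c_\star+o_\PP(\sqrt N)$. On $\{Z_M\ge e^{2L}\}$ we have $M_N\ge t_*-1$. By \eqref{eq:markov} at time $t_*$, whp $M_N\le t_*+4L$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:alg}}
Take $M$ as in \eqref{eq:affine}, so that $c_\star(M_N-\E M_N)=\sum_{i\le M}Y_i+o_\PP(\sqrt N)$. Martingale increments are orthogonal. So by \eqref{eq:approx}, replacing each $Y_i$ by $Y_i^k$ changes the sum by an arbitrarily small multiple of $\sqrt N$ in $L^2$, once $k$ is large.

Next replace $M$ by $\lfloor\alpha N\rfloor$, both in the range of the sum and in \eqref{eq:Yk}. This adds or removes $o(N)$ terms. By Lemma \ref{lem:se} with $s=1$, it changes each other term by $o(1)$ in $L^2$, uniformly in $i$. So the sum changes by $o(\sqrt N)$ in $L^2$.

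Finally, estimate each conditional expectation in \eqref{eq:Yk} by averaging over $N$ independent resamplings of the rows that are not conditioned on. This takes polynomial time and estimates the whole sum with mean square error $O(1)$. Output the estimate divided by $c_\star$. \qed

\begin{thebibliography}{99}

\bibitem{ALS} E. Abbe, S. Li and A. Sly, \emph{Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron}, FOCS 2021.

\bibitem{Alt} D. J. Altschuler, \emph{Critical window of the symmetric perceptron}, arXiv:2205.02319.

\bibitem{Alt2} D. J. Altschuler, \emph{Zero-one laws for random feasibility problems}, arXiv:2309.13133.

\bibitem{APZ} B. Aubin, W. Perkins and L. Zdeborov\'a, \emph{Storage capacity in symmetric binary perceptrons}, J. Phys. A \textbf{52} (2019), 294003.

\bibitem{BM} M. Bayati and A. Montanari, \emph{The dynamics of message passing on dense graphs, with applications to compressed sensing}, IEEE Trans. Inform. Theory \textbf{57} (2011), 764--785.

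\bibitem{2SAT} B. Bollob\'as, C. Borgs, J. T. Chayes, J. H. Kim and D. B. Wilson, \emph{The scaling window of the 2-SAT transition}, Random Struct. Algorithms \textbf{18} (2001), 201--256.

\bibitem{Bol} E. Bolthausen, \emph{An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model}, Comm. Math. Phys. \textbf{325} (2014), 333--366.

\bibitem{Car} G. Carenini, \emph{A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture}, ECCC TR26-229, 2026.

\bibitem{CDP} W.-K. Chen, P. Dey and D. Panchenko, \emph{Fluctuations of the free energy in the mixed $p$-spin models with external field}, Probab. Theory Related Fields \textbf{168} (2017), 41--53.

\bibitem{DS} J. Ding and N. Sun, \emph{Capacity lower bound for the Ising perceptron}, STOC 2019; arXiv:1809.07742.

\bibitem{DGHL} H. Du, S. Gong, B. Huang and Z. Li, \emph{Free energy fluctuations of symmetric perceptron models up to and including criticality}, arXiv:2610.31736.

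\bibitem{FMM} Z. Fan, S. Mei and A. Montanari, \emph{TAP free energy, spin glasses, and variational inference}, Ann. Probab. \textbf{49} (2021), 1--45.

\bibitem{GB} C. Gerbelot and R. Berthier, \emph{Graph-based approximate message passing iterations}, Inf. Inference \textbf{12} (2023).

\bibitem{GL} S. Gong and S. Li, \emph{Strong freezing in binary perceptron models}, arXiv:2610.06275.

\bibitem{GT} F. Guerra and F. L. Toninelli, \emph{Central limit theorem for fluctuations in the high temperature region of the Sherrington--Kirkpatrick spin glass model}, J. Math. Phys. \textbf{43} (2002), 6224--6237.

\bibitem{HH} P. Hall and C. C. Heyde, \emph{Martingale Limit Theory and Its Application}, Academic Press, 1980.

\bibitem{Huang} B. Huang, \emph{Capacity threshold for the Ising perceptron}, FOCS 2024; arXiv:2404.18902.

\bibitem{JM} A. Javanmard and A. Montanari, \emph{State evolution for general approximate message passing algorithms, with applications to spatial coupling}, Inf. Inference \textbf{2} (2013), 115--144.

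\bibitem{KM} W. Krauth and M. M\'ezard, \emph{Storage capacity of memory networks with binary couplings}, J. Physique \textbf{50} (1989), 3057--3066.

\bibitem{NS} S. Nakajima and N. Sun, \emph{Sharp threshold sequence and universality for Ising perceptron models}, SODA 2023, 638--674.

\bibitem{OAIperc} OpenAI, \emph{The free energy of the Ising random perceptron}, preprint, github.com/openai/math, 2026.

\bibitem{OAIsat} OpenAI, \emph{Linear variance of the random 3-SAT hitting time}, preprint, github.com/openai/math, 2026.

\bibitem{PX} W. Perkins and C. Xu, \emph{Frozen 1-RSB structure of the symmetric Ising perceptron}, STOC 2021, 1579--1588.

\bibitem{SS} A. Sah and M. Sawhney, \emph{Distribution of the threshold for the symmetric perceptron}, arXiv:2301.10701.

\bibitem{Shm} Y. Shmalo, \emph{The storage capacity of the Ising perceptron: verification of the outstanding numerical conditions}, arXiv:2607.11010.

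\bibitem{Tal1} M. Talagrand, \emph{Intersecting random half cubes}, Random Struct. Algorithms \textbf{15} (1999), 436--449.

\bibitem{Tal2} M. Talagrand, \emph{Mean Field Models for Spin Glasses, Volume II}, Springer, 2011.

\bibitem{Wil} D. B. Wilson, \emph{On the critical exponents of random $k$-SAT}, Random Struct. Algorithms \textbf{21} (2002), 182--195.

\bibitem{Xu} C. Xu, \emph{Sharp threshold for the Ising perceptron model}, Ann. Probab. \textbf{49} (2021), 2399--2415.

\end{thebibliography}

\section*{Appendix}

Determinants of TAP Hessians are estimated by free probability in \cite{FMM}. We use the standard method of characteristics for the resolvent instead.

\begin{proof}[Proof of Lemma \ref{lem:det}]
The matrix $DA$ is symmetric. So $\tilde A=-A+\ii\eta D=I+(B+\ii\eta-W)D$ satisfies $\tilde A^*\tilde A=J$, and
\[
\tfrac12\log\det J=\Phi(G,D):=\log\big|\det\big(I+(B+\ii\eta-W)D\big)\big| .
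\]

\emph{Deterministic $D$.} Let $D=D(y)$ for deterministic $y\in\cY_{\delta_N}$, where $\delta_N\to0$. We claim that
\begin{equation}\label{eq:detmean}
\E\Phi(G,D)/N=bd+O(\eta)+o(1).
\end{equation}
The functions
\[
\gamma_1(z)=\E\frac{\sech^2\sH}{1+z\sech^2\sH},\qquad\gamma_2(z)=\alpha\,\E\frac{F'(\sh)}{1+zF'(\sh)}
\]
are analytic near $0$, with $\gamma_1(z)=b-\kappa_1z+O(z^2)$ and $\gamma_2(z)=d-\kappa_2z+O(z^2)$. By \eqref{eq:AT} and the implicit function theorem, for small $\eta$ the equations
\[
z_1+\gamma_2(z_2)=d+\ii\eta,\qquad z_2+\gamma_1(z_1)=b+\ii\eta
\]
have a solution with
\[
z_1=\ii\eta\,\frac{1+\kappa_2}{1-\kappa_1\kappa_2}+O(\eta^2),\qquad z_2=\ii\eta\,\frac{1+\kappa_1}{1-\kappa_1\kappa_2}+O(\eta^2).
\]
Abbreviate $\gamma_j=\gamma_j(z_j)$, and put $\beta(t)=(z_1+t\gamma_2,\,z_2+t\gamma_1)$ for $t\in[0,1]$. This segment ends at $(d+\ii\eta,b+\ii\eta)$. At both of its endpoints, and hence along all of it, both imaginary parts are at least some $\eta_0>0$.

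For $\beta\in\mathbb C^2$ with both imaginary parts above $\eta_0/2$, let
\[
Q=\big(D^{-1}+\diag(\beta_1I_N,\beta_2I_M)-\sqrt t\,W\big)^{-1},\qquad\Lambda(t,\beta)=\frac1N\E\log\det(Q^{-1}D),
\]
with a continuous branch of the logarithm. Then $\|Q\|\le2/\eta_0$. Let $\chi_1,\chi_2$ be the traces of the two diagonal blocks of $Q$, divided by $N$. Write $\partial_j$ for $\partial/\partial\beta_j$. Then $\bar\chi_j:=\E\chi_j=\partial_j\Lambda$. Gaussian integration by parts gives
\[
\partial_t\Lambda=-\E[\chi_1\chi_2]-\frac1{N^2}\,\E\sum_{j\le N,\ i\le M}Q_{j,N+i}^2=-\bar\chi_1\bar\chi_2+O(1/N),
\]
where the second equality uses the Poincar\'e inequality to bound $\Cov(\chi_1,\chi_2)$. The error term is analytic in $\beta$. By Cauchy's estimate, its $\beta$-derivatives along the segment are also $O(1/N)$.

Put $e_j(t)=\bar\chi_j(t,\beta(t))-\gamma_j$. Differentiating the last display in $\beta_j$ gives
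\[
e_j'(t)=-e_2\,\partial_1\bar\chi_j-e_1\,\partial_2\bar\chi_j+O(1/N).
\]
The coefficients are $O(\eta_0^{-2})$, and $e_j(0)\to0$ by the assumption on $y$. By Gr\"onwall's inequality, $e_j\to0$ uniformly on $[0,1]$. Hence
\[
\frac d{dt}\Lambda(t,\beta(t))=-\bar\chi_1\bar\chi_2+\gamma_2\bar\chi_1+\gamma_1\bar\chi_2+o(1)=\gamma_1\gamma_2+o(1).
\]
The entries of $D$ are bounded, so $\operatorname{Re}\Lambda(0,\beta(0))=O(\eta)$. Also $\gamma_1\gamma_2=bd+O(\eta)$. Integrating over $t$ and taking real parts proves \eqref{eq:detmean}. The sequence $y$ was arbitrary, so \eqref{eq:detmean} is uniform over $\cY_{\delta_N}$.

\medskip
\emph{Random $D$.} Fix $\eta$ so that the term $O(\eta)$ in \eqref{eq:detmean} is below $\theta/4$. The gradient of $\Phi$ in $G$ has norm at most $C\sqrt N/\eta$, and the entries of $G$ have variance $1/N$. So for each fixed $D$, Gaussian concentration gives
\[
\PP\big(\Phi(G,D)>\E\Phi(G,D)+\theta N/4\big)\le e^{-c\theta^2\eta^2N^2}.
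\]
If $\|G\|\le3$, then \eqref{eq:Jlower} holds for every real diagonal $D$, so $\|\tilde A^{-1}\|\le C/\eta$. Consequently $|\Phi(G,D)-\Phi(G,D')|\le CN\|D-D'\|/\eta$.

By Lemma \ref{lem:se}, we can choose $\delta_N\to0$ so that $y^k\in\cY_{\delta_N}$ whp. The set $\{D(y):y\in\cY_{\delta_N}\}$ contains a net in operator norm, of mesh $\theta\eta/(4C)$, with $e^{O(N)}$ elements. A union bound over this net shows that whp $\Phi(G,D(y))\le N(bd+\theta)$ for all $y\in\cY_{\delta_N}$ simultaneously. In particular, this holds for $y=y^k$.
\end{proof}

\end{document}
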